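\documentclass[11pt]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\cee}{\mathbb{C}}
\newcommand{\cp}{\mathbb{CP}^2}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Symplectic branched coverings without negative nodes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed symplectic 4-manifold is, up to deformation, a simple covering of $\cp$ branched along a symplectic curve whose only singularities are ordinary cusps and positive nodes. This removes the negative nodes from the existence theorem of Auroux and Auroux--Katzarkov, and the covering map can be made pseudoholomorphic. It follows that any two integral symplectic 4-manifolds have a common symplectic branched cover.
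\end{abstract}

\maketitle

\section{Introduction}

Generic projection turns questions about algebraic surfaces into questions about plane curves with nodes and cusps. To do the same for a closed symplectic $4$--manifold $(X,\omega)$, one has to:
\begin{enumerate}
\item {\em present} $X$ as a covering of $\cp$ branched along a symplectic curve $D$,
\item {\em recover} the symplectic structure from $D$ and the monodromy of the covering, and
\item {\em arrange} that the singularities of $D$ are those of a complex curve, so that $D$ is pseudoholomorphic.
\end{enumerate}
Steps 1 and 2 were carried out by Auroux \cite{aur} and Auroux--Katzarkov \cite{AK}. Their curves, however, may have double points of either sign, and a curve with a negative double point is not holomorphic for any tame almost complex structure. Whether negative nodes are forced by some symplectic manifolds, or only reflect the method of construction, was left open in those papers; see the discussion in \cite{aursurvey}. Our main result is that step 3 is always possible.

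Let $\Omega$ be the Fubini--Study form giving a line area $1$, and let $f:X\to\cp$ be a smooth map from a closed oriented $4$--manifold. A point of $X$ is a {\em fold} if $f(v,u)=(v,u^2)$ in suitable oriented charts centered there, and the image of $\{u=0\}$ is symplectic. We say $f$ is {\em holomorphic near} a point if, in some oriented chart of $X$, it is a holomorphic map to $\cp$ with finite fibers. The complex structure of such a chart is determined by $f$. A {\em cusp} is a point near which $f$ is holomorphically equivalent to $(v,u^3-uv)$. We call $f$ a {\em symplectic covering} if it preserves orientation at its regular points and is holomorphic near each critical point that is not a fold. Such a map induces a symplectic form $\omega_f$ in the class $f^*[\Omega]$, well defined up to isotopy (Lemma \ref{formlemma}). The covering is {\em generic} if all critical points are folds or cusps, and $f$ is injective on the critical set apart from transverse double points between folds. These are the {\em nodes} of the branch curve, and their signs are computed by orienting both branches with $\Omega$.

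\begin{theorem}\label{T:Main}
Let $(X,\omega)$ be a closed symplectic $4$--manifold, not necessarily connected, with $[\omega]$ integral. For each sufficiently large $k$ and each $m\geq m_0(k)$ there is a generic symplectic covering $f:X\to\cp$ inducing the form $km\,\omega$, all of whose nodes are positive. Moreover there are almost complex structures $J$ on $X$ and $J_0$ on $\cp$, tamed by $\omega$ and $\Omega$, such that $df\circ J=J_0\circ df$.
\end{theorem}

Every symplectic form can be deformed to an integral one. Hence a closed oriented $4$--manifold is symplectic if and only if it is a generic covering of $\cp$ branched along a curve with nodes and cusps that is holomorphic for some tame almost complex structure. Curves of this kind can be studied with pseudoholomorphic methods and positive braid factorizations, as in \cite{GS}, \cite{KK}. The theorem says that no symplectic manifold is lost by restricting attention to them.

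The last assertion is a symplectic counterpart of Noether normalization. It gives a finite pseudoholomorphic map to the plane, where Donaldson's theorem \cite{don} gives a pencil. One can therefore take fiber products:

\begin{cor}\label{commoncover}
Let $(X_1,\omega_1)$ and $(X_2,\omega_2)$ be closed connected symplectic $4$--manifolds with integral symplectic classes. There is a closed connected $4$--dimensional symplectic submanifold $Y\subset X_1\times X_2$ whose projections to $X_1$ and $X_2$ are both branched coverings, and are pseudoholomorphic for suitable tame almost complex structures.
\end{cor}

\begin{proof}
Apply Theorem \ref{T:Main} to $X_1\sqcup X_2$, obtaining maps $f_i:(X_i,J_i)\to(\cp,J_0)$. The two branch curves meet transversely at smooth points, so $f_1$ and $f_2$ are transverse. Their fiber product is thus a closed $4$--dimensional submanifold of $X_1\times X_2$. It is invariant under $J_1\oplus J_2$, and so is symplectic. Its projection to $X_1$ is a local diffeomorphism where $f_2$ is regular, and is locally a copy of $f_2$ where $f_1$ is regular. Where both are critical it is a double branched covering, being the pullback of one fold by a transverse one. The same holds for the other projection, and we take $Y$ to be any component.
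\end{proof}

The mechanism behind the theorem can be seen in an example. For $0<c<1$, the symplectic planes $\{v=u\}$ and $\{v=u+c\bar u\}$ in $\cee^2$ meet negatively. Apply the map $(u,v)\mapsto(x,y)=(v,v^2-u^2)$, which folds along a line through the node. The first plane goes to $\{y=0\}$, while along the second we have
\[
y=2c|u|^2+c^2\bar u^2,\qquad\mbox{so that}\quad \re y\geq0 .
\]
A small translation of the second image in the $y$ direction now makes the two disjoint. In terms of braid monodromy, this is the substitution given by the relation
\begin{equation}\label{relation}
(\sigma_2\sigma_1\sigma_3\sigma_2)\,\sigma_1^{-2}=(\sigma_3^{-1}\sigma_2\sigma_3)(\sigma_1\sigma_2\sigma_1^{-1})
\end{equation}
on four strands: a fold absorbs a negative node, and two positive half twists remain. If the planes are branches of the branch curve of a covering, they come from different sheets, and we are free to translate one without the other.

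\begin{proof}[Proof of Theorem \ref{T:Main}]
We begin with the Auroux--Katzarkov covering for $k\omega$, recalled in Theorem \ref{AKthm}. In Theorem \ref{thm2} we compose it with a holomorphic map $g:\cp\to\cp$, given by forms of degree $m$, that has a fold through each negative node. We then alter the composition so that it becomes generic with only positive nodes, and check that the induced form is $km\,\omega$ up to symplectomorphism. The almost complex structures are provided by Lemma \ref{Jlemma}.
\end{proof}

The composition $g\circ f$ is far from generic. Its critical set is a plumbing configuration, made of the critical surface of $f$ and the preimage of the critical curve of $g$. The latter surface covers its image many times, and these sheets have to be separated without creating new negative nodes. Theorem \ref{foldthm} shows that the branch curve can be moved with any prescribed velocity that is holomorphic near the plumbing points and finitely many other points. In Section \ref{nodesec} we find a velocity that separates the sheets and also performs the translation in the example.

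\subsection*{Additional remarks}
Our approach has some resemblance to that of Gay and Mark \cite{GM}. They assemble a fibered model for a neighborhood of a symplectic plumbing out of product pieces and standard pieces at the crossings, so that a relation between monodromies becomes a symplectic operation in that neighborhood. We do something analogous for a covering map, with the relation \eqref{relation}. The operation changes the map and not the manifold, so we have no need of convexity.

The closest earlier work is the degree doubling formula of Auroux and Katzarkov \cite{AKdouble}. From it we take the idea of squeezing the branch curve toward a line, composing with a projection of a Veronese surface, and perturbing. In their formula the old braid factorization, including any negative factors, reappears inside the new one. What is new here is the placement of the folds at the negative nodes, together with a perturbation that cancels them. Creation and cancellation of nodes for plane curves, without a covering to preserve, is studied in \cite{AKS}.

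We do not claim that the approximately holomorphic maps of \cite{aur} themselves have only positive nodes, and we obtain only the multiples $km$ of $[\omega]$ in the statement. Nor do we prove that our curves are unique up to isotopy.

\section{Plumbed Folds}

Let $f:X\to\cp$ be a symplectic covering. At a critical point $df$ has rank $2$ or $0$. In the first case the image of $df$ is oriented by $\Omega$, and this orients $\ker df$. In the second case $f$ is holomorphic near the point. Call an exact $2$--form $\eta$ {\em adapted} to $f$ if it is positive on $\ker df$ at the points of rank $2$, and tames the complex structure at the points of rank $0$. The first condition is equivalent to $f^*\Omega\wedge\eta>0$.

The following is a version of the Thurston argument, as used in \cite{aur} and \cite{gompf}. We give the proof because we must pass through points of rank $0$.

\begin{lemma}\label{formlemma}
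Let $f$ be a symplectic covering.
\begin{itemize}
\item[(a)] Adapted forms exist. If $\eta$ is adapted then $\omega_f=f^*\Omega+\kappa\eta$ is symplectic for small $\kappa>0$, and up to isotopy it depends only on $f$.
\item[(b)] Let $f_b$ be a smooth family of symplectic coverings with $f_0=f$. Suppose that on a fixed neighborhood of the points where $df=0$, all $f_b$ are holomorphic for the same complex structure. Then $\omega_{f_b}$ is isotopic to $\omega_f$ for small $b$.
\item[(c)] Let $g:\cp\to\cp$ be a holomorphic map given by forms of degree $m\geq1$, with critical curve $G$. Suppose $f$ is holomorphic near $f^{-1}(G)$, and that $g^*\Omega$ is positive on the image of $df$ at each fold near which $f$ is not holomorphic. Then $g\circ f$ is a symplectic covering, and $\omega_{g\circ f}$ is isotopic to $m\,\omega_f$.
\end{itemize}
\end{lemma}

\begin{proof}
We start with a criterion. Let $(\alpha_t,\eta_t)$ be a compact continuous family of pairs of $2$--forms with $\alpha_t^2\geq0$. Suppose that whenever $\alpha_t^2$ vanishes at a point $p$, one of the following holds:
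\begin{itemize}
\item $\alpha_t\wedge\eta_t>0$ at $p$, or
\item there is a complex structure near $p$, tamed by $\eta_t$, for which $\alpha_s$ is a semipositive $(1,1)$--form for all $s$ near $t$.
\end{itemize}
Then $\alpha_t+\kappa\eta_t$ is nondegenerate for all $t$ and all small $\kappa>0$. Indeed, by compactness it suffices to check this near each pair $(t,p)$. In the second case the sum tames the complex structure. In the first case, or if $\alpha_t^2>0$ at $p$, we use $(\alpha+\kappa\eta)^2=\alpha^2+2\kappa\,\alpha\wedge\eta+\kappa^2\eta^2$.

(a) On a small ball $B$ about a critical point $p$ there is an adapted form $d\vartheta$: take the standard K\"ahler form of a holomorphic chart, or a suitably signed area form in $u$ at a fold. Since $p$ is isolated in its fiber, we may assume $f(p)\notin f(\partial B)$. Choose a function $\chi\geq0$ on $\cp$ that is positive at $f(p)$ and vanishes near $f(\partial B)$. Then $d((\chi\circ f)\vartheta)$ extends by zero to an exact form on $X$, whose restriction to $\ker df$ is that of $(\chi\circ f)\,d\vartheta$. A finite sum of such forms is adapted. Adapted forms make up a convex set, so the criterion and Moser's theorem give the rest.

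(b) The critical points of $f_b$ are close to those of $f$, so a form $\eta$ adapted to $f$ is adapted to $f_b$ for small $b$. Apply the criterion to $(f_b^*\Omega,\eta)$, and then Moser's theorem.

(c) The map $h=g\circ f$ is holomorphic wherever $f$ is. At the remaining points $f$ is a fold, $g$ is a local diffeomorphism, and $h$ is a fold by hypothesis. Let $\eta$ be adapted to $h$, and put
\[
\alpha_t=f^*\bigl((1-t)m\,\Omega+t\,g^*\Omega\bigr),\qquad 0\leq t\leq1 .
\]
These forms are cohomologous and satisfy $\alpha_t^2\geq0$. Suppose $\alpha_t^2$ vanishes at $p$, so that $p$ is critical for $h$, and also for $f$ if $t<1$. If $dh=0$ at $p$, then $f$ is holomorphic near $p$ and the second case of the criterion holds. Otherwise $\alpha_t$ is a positive multiple of $h^*\Omega$ at $p$, and the first case holds. The same observations at $t=0$ show that $\eta$ is adapted to $f$, and Moser's theorem finishes the proof.
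\end{proof}

A small perturbation of a symplectic covering need not be a branched covering at all: the map $u\mapsto u^2+\epsilon\bar u$ reverses orientation near the origin. To perturb within the class of coverings we use a model for a neighborhood of the whole critical set.

Let $h:X\to\cp$ be a symplectic covering with critical set $R$, and let $P\subset R$ be a finite set near which $h$ is holomorphic. We say that $h$ is {\em plumbed} at $P$ if the following hold.
\begin{enumerate}
\item[i.] $R^*=R-P$ consists of folds and has no compact component.
\item[ii.] A neighborhood of $R^*$ is identified with a neighborhood of the zero section in $R^*\times\cee$, in such a way that
\[
h(v,u)=\Theta(v,u^2),
\]
where $\Theta(v,y)$ is a local diffeomorphism from a neighborhood of the zero section to $\cp$.
\item[iii.] This identification and $\Theta$ are holomorphic for $v$ near $P$.
\end{enumerate}

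\begin{example}\label{holex}
A holomorphic map $g$ to $\cp$ has a holomorphic model as in (ii) along any noncompact connected Riemann surface $S$ of folds. Recall that holomorphic vector bundles on $S$ are trivial and that their exact sequences split. So we can lift $g|_S$ to $\tilde g:S\to\cee^3-0$ and find $\tilde n:S\to\cee^3$ such that $\Theta(v,y)=[\tilde g(v)+y\,\tilde n(v)]$ is a local biholomorphism along $y=0$. Near $S$ write $g=\Theta(a,\varphi)$, where $a$ is a retraction to $S$ and $\varphi$ vanishes on $S$ to order exactly two. Multiplying $\tilde n$ by a nowhere zero function, we can make the quadratic part of $\varphi$ the square of a frame of the conormal bundle. Then $\varphi=u^2$ for a holomorphic function $u$, and $(a,u)$ is the required identification.
\end{example}

\begin{theorem}\label{foldthm}
Suppose $h$ is plumbed at $P$. Let $h_b:X\to\cp$ be a smooth family of maps, with $b$ near $0$ in a finite-dimensional vector space, such that $h_0=h$ and all $h_b$ are holomorphic on a fixed neighborhood $W$ of $P$, for the complex structure determined by $h$. Then for small $b$ there is a smooth family of symplectic coverings $h'_b$, with $h'_0=h$, having the following properties.
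\begin{itemize}
\item $h'_b=h_b$ on $R$ and on a fixed neighborhood $W'\subset W$ of $P$.
\item All critical points of $h'_b$ outside $W'$ are folds.
\item Near each point of $R^*$, the critical set of $h_b'$ is a surface depending smoothly on $b$.
\item The form induced by $h'_b$ is isotopic to $\omega_h$.
\end{itemize}
\end{theorem}

\begin{proof}
Choose compact subsurfaces $R_1\subset R_2\subset R_3$ of $R^*$, each in the interior of the next. We take $R_1$ so large that $R-\inter R_1$ lies in $W$ and the model is holomorphic near $R^*-\inter R_1$. Let $\Delta$ be the disk $\{|u|\leq3\delta\}$. For small $\delta$ the tube $R_3\times\Delta$ lies in the domain of the model and meets $R$ only in its zero section, and its part over $R_3-\inter R_1$ lies in $W$.

For small $b$ we can write $h_b=\Theta(a_b,\varphi_b)$ on this tube, with $(a_b,\varphi_b)$ close to $(v,u^2)$. The map $(a_b,u)$ is an embedding close to the inclusion, and its image contains $R_2\times\Delta$. Using it as a new system of coordinates, we have
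\[
h_b(v,u)=\Theta(v,\psi_b(v,u))\quad\mbox{on } R_2\times\Delta,\qquad \psi_0=u^2 ,
\]
and $\psi_b$ is holomorphic for $v$ near $R_2-\inter R_1$. Choose a function $\rho(v)$ equal to $1$ near $R_1$ and $0$ near $\partial R_2$, and a function $\chi(u)$ equal to $1$ for $|u|\leq\delta$ and $0$ for $|u|\geq2\delta$. Set
\[
\psi'_b(v,u)=\psi_b(v,u)+\rho(v)\chi(u)\bigl(u^2+\psi_b(v,0)-\psi_b(v,u)\bigr),
\]
and define $h'_b$ to be $\Theta(v,\psi'_b)$ on $R_2\times\Delta$ and $h_b$ elsewhere. This is a smooth family with $h'_0=h$. We did not change the coordinate $u$, so $h_b'=h_b$ on $R$. The two maps also agree on a fixed neighborhood $W'$ of $R-\inter R_2$ with compact closure in $W$. There $h_b'$ is holomorphic, and its fibers are finite because it is close to a map with finite fibers.

For $|u|\leq\delta$ and every $v\in R_2$, the function $\psi'_b$ is holomorphic in $u$: either $\rho(v)=1$, or $\psi_b$ is itself holomorphic. It is close to $u^2$, so it has just one critical point $u_b(v)$ there, which is nondegenerate and depends smoothly on $(v,b)$. Consider the function
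\begin{equation}\label{defining}
y_b=y-\psi'_b(v,u_b(v))
\end{equation}
of the coordinates $(v,y)$ given by $\Theta$. Its pullback by $h'_b$ is $(u-u_b(v))^2$ times a smooth function close to $1$, hence is the square of a fiber coordinate. The surface $\{y_b=0\}$ is $C^1$--close to $\{y=0\}$, hence is symplectic. So these critical points are folds. For later use, note that $y_b$ is holomorphic for $v$ near $\partial R_2$.

The complement of $W'\cup(\inter R_2\times\{|u|<\delta/2\})$ is a compact set of regular points of $h$. For small $b$ the map $h'_b$ is regular and orientation-preserving there. This proves everything but the last claim, which is Lemma \ref{formlemma}(b).
\end{proof}

The first and third properties determine how the branch curve moves. Let $\xi$ be the derivative of $h_b$ at $b=0$ in some direction, and let $j_b$ parametrize the critical surface near $p\in R^*$. The derivative of $h'_b\circ j_b$ differs from $\xi$ by a vector in the image of $dh$. Thus {\em the normal velocity of the branch coming from $p$ is the class of $\xi(p)$ in $\coker dh_p$.}

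\section{Negative Nodes}\label{nodesec}

We first recall the form in which we use the work of Auroux and Katzarkov. Let $L$ be the line $\{[*:*:0]\}$, and regard the complement of the {\em pole} $[0:0:1]$ as the total space of $\OO(1)\to L$. Multiplication by $\lambda>0$ in the fibers extends to an automorphism $\mu_\lambda$ of $\cp$.

A {\em braided curve} of degree $d$ is a subset $D\subset\OO(1)$ that is locally a union of $d$ disjoint smooth graphs, except over finitely many {\em special} points of $L$. Near a special point there is a holomorphic coordinate $\zeta$ on $L$, and a holomorphic linear fiber coordinate $w$, in which $D$ consists of $d-2$ nonzero constant graphs together with one of
\[
w^2=\zeta,\qquad w^2=\zeta^2,\qquad w^2=\zeta^3,\qquad w(w-\bar\zeta)=0 .
\]
These are a tangency, a positive node, a cusp and a negative node. The braid monodromy of $D$ expresses the full twist on $d$ strands as a product of conjugates of $\sigma_1$, $\sigma_1^2$, $\sigma_1^3$ and $\sigma_1^{-2}$. Conversely, one builds a braided curve from such a factorization by extending a map to the configuration space of $d$ points in the fiber. In doing so we may prescribe the special points and the coordinates $(\zeta,w)$ at each. We may also require the graphs to be constant, in given holomorphic trivializations, near finitely many other points.

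A {\em simple monodromy} is a homomorphism $\pi_1(\cp-D)\to S_n$ taking meridians to transpositions, which are disjoint at each node and have exactly one letter in common at each cusp. It determines an $n$--fold branched covering $f$. We give the total space the charts $(z,\sqrt{w-\gamma(z)})$ at ramification points over a graph $w=\gamma(z)$, and the usual complex charts over tangencies and cusps. Then $f$ is holomorphic wherever $D$ is. Away from the tangencies and cusps, $\mu_\lambda(D)$ converges to $L$ in the $C^1$ sense as $\lambda\to0$. Hence $\mu_\lambda\circ f$ is a generic symplectic covering for small $\lambda$.

\begin{theorem}[Auroux \cite{aur}, Auroux--Katzarkov \cite{AK}]\label{AKthm}
Let $(X,\omega)$ be a closed symplectic $4$--manifold with $[\omega]$ integral. For all sufficiently large $k$ there is a braided curve with a simple monodromy such that the associated covering, with the form $\omega_{\mu_\lambda\circ f}$ for small $\lambda$, is symplectomorphic to $(X,k\omega)$. This symplectic manifold depends only on the braid factorization and the simple monodromy.
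\end{theorem}

The disconnected case follows from the connected one. Use the same $k$ for each component, and squeeze the curves toward generic distinct sections of $\OO(1)$. Their union is isotopic to a braided curve, and the transpositions at the new nodes are disjoint.

\begin{theorem}\label{thm2}
In the situation of Theorem \ref{AKthm}, suppose the braided curve has degree $d$ and $N$ negative nodes. Let $m$ satisfy $m\geq d+2$ and $3m-3\geq N$. Then there is a generic symplectic covering $f':X\to\cp$ with the following properties:
\begin{itemize}
\item $(X,\omega_{f'})$ is symplectomorphic to $(X,km\,\omega)$.
\item $f'$ is holomorphic near the preimage of each singular point of its branch curve. In particular, all of its nodes are positive.
\end{itemize}
\end{theorem}

\begin{proof}
{\em Step 1: the map $g$.} Let $g:\cp\to\cp$ be a general projection of the $m$th Veronese surface. By the generic projection theorem (see \cite{CF}), the Jacobian of $g$ vanishes simply along a smooth curve $G$ of degree $3m-3$, the restriction $g|_G$ is birational onto its image, and all but finitely many points of $G$ are folds. In particular $dg$ has complex rank one along $G$, so $\Lambda=\coker(dg)|_G$ is a holomorphic line bundle. By the Euler sequence it is a quotient of $\OO(m)^{3}|_G$, and therefore
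\begin{equation}\label{degree}
\deg\Lambda\geq m(3m-3).
\end{equation}

After composing $g$ with a general linear automorphism of the source, we can assume that $L$ is transverse to $G$, that $g|_L$ is an immersion, and that $g$ is injective on $L\cup G$ outside a finite set. For the second condition we need only avoid the one-parameter family of lines tangent to $\ker dg$. For the third it suffices that $L$ contain exactly one preimage of some regular value. Let $T\subset L$ be the finite set of points that lie on $G$ or have the same image as some other point of $L\cup G$.

Fix $q\in L\cap G$, a local coordinate $z$ on $L$ and a linear fiber coordinate $w$. Choose holomorphic coordinates $(x,y)$ at $g(q)$ in which a neighborhood of $q$ in $L$ maps onto $\{y=0\}$. Then $y\circ g=wK(z,w)$ for some holomorphic $K$. Along $L$ the Jacobian of $g$ is a unit times $K(z,0)$, so $K(z,0)$ has a simple zero at $q$. Taking $\zeta=K(z,0)$ as our coordinate on $L$, we get
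\begin{equation}\label{local}
y\circ g=w\,(\zeta+O(|w|)).
\end{equation}
Note that $\partial_y$ spans $\Lambda$ near $q$.

\smallskip
{\em Step 2: the covering $f$.} Realize the given braid factorization by a curve whose negative nodes lie at $N$ of the $3m-3$ points of $L\cap G$, in the coordinates $(\zeta,w)$ just chosen. Arrange that the curve consists of constant graphs near all other points of $T$.

For $q\in L\cap G$, the preimage of the line through $q$ and the pole is a compact Riemann surface $F_q$. On it $w$ is a meromorphic function with $d$ simple critical points and $n$ simple poles. The poles are the preimages of $[0:0:1]$, and we number them $1,\ldots,n$. Over a small disk $\{|\zeta|\leq3r\}$ about $q$, the covering is a map defined on the product of the disk with $F_q-\{\mbox{poles}\}$. If $q$ is not a node, this map is $(\zeta,c)\mapsto(\zeta,w(c))$. If $q$ is a negative node, its two transpositions are disjoint, so $w$ has two distinct critical points $c_1,c_2$ with value $0$. For small $r$ the covering is then
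\[
(\zeta,c)\mapsto\bigl(\zeta,\ w(c)+\chi(c)\bar\zeta\,\bigr),
\]
where $\chi$ equals $1$ near $c_2$ and is supported in a small disk about $c_2$.

Choose a smooth function $\beta:[0,3r]\to[0,1]$ that vanishes exactly on $[0,r]$ and equals $1$ on $[2r,3r]$. At each negative node we deform the covering by replacing $\bar\zeta$ in the last formula with $(1-t+t\beta(|\zeta|))\bar\zeta$, for $0\leq t\leq1$. After composing with $\mu_\lambda$ for small $\lambda$, this is a family of symplectic coverings with no points of rank $0$. From now on $f$ denotes the member at $t=1$, including the factor $\mu_\lambda$, and $D$ denotes its branch curve. By Lemma \ref{formlemma}(b), the form $\omega_f$ is still $k\omega$ up to symplectomorphism. Each negative node has been replaced by the two branches
\begin{equation}\label{branches}
w=0\qquad\mbox{and}\qquad w=\lambda\beta(|\zeta|)\bar\zeta ,
\end{equation}
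coming from $c_1$ and $c_2$. They coincide along $\{w=0,\ |\zeta|\leq r\}$, which we call a {\em double disk}. On the first branch $y\circ g=0$. On the second, \eqref{local} gives $y\circ g=\lambda\beta|\zeta|^2(1+O(\lambda))$. Thus for small $\lambda$,
\begin{equation}\label{oneside}
\re(y\circ g)\geq0\quad\mbox{on the second branch.}
\end{equation}

We may suppose that the disks $\{|\zeta|\leq 3r\}$ are disjoint and contain no special point or point of $T$ besides their centers. Having taken $r$ small, choose $r'>0$ so small that each bidisk $\{|\zeta|\leq3r,\ |w|\leq3r'\}$ is mapped by $g$ into the chart $(x,y)$, and meets $G$ in a graph over the $w$--disk that lies in $\{|\zeta|<r\}$ and along which $\partial_y$ spans $\Lambda$. Let $B_q=\{|\zeta|\leq3r,\ |w|\leq r'\}$. These choices do not depend on $\lambda$, which we will decrease finitely many more times.

For small $\lambda$ the set $D\cap G$ lies in the interiors of the $B_q$, so $f$ is holomorphic near $f^{-1}(G)$. The non-holomorphic part of $D$ is $C^1$--close to $L$, and $g^*\Omega$ is positive on $L$. By Lemma \ref{formlemma}(c), the map
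\[
h=g\circ f
\]
is a symplectic covering inducing $km\,\omega$ up to symplectomorphism. Its critical set is $R=R_f\cup f^{-1}(G)$, where $R_f$ is the critical surface of $f$.

\smallskip
{\em Step 3: the plumbing.} We claim that for small $\lambda$ there are only finitely many pairs of distinct points $a,a'\in D\cup G$ with $g(a)=g(a')$, and that $f$ is holomorphic near their preimages. This is clear for pairs in $G$, so suppose $a\in D$. Along any sequence of such pairs with $\lambda\to0$, a subsequence converges to a pair $a_0\in L$, $a_0'\in L\cup G$. Either $a_0\neq a_0'$, or $g$ is not locally injective at $a_0$. In both cases $a_0\in T$.

Let $U$ be a union of small open disks about the points of $T$, over which $D$ is holomorphic. For small $\lambda$, the point $a$ therefore lies over a fixed compact subset of $U$, and so does $a'$ if $a'\in D$. The equation $g(a)=g(a')$ defines an analytic subset of $D|_U\times(D|_U\cup G)$. By what we have just shown, its irreducible components not contained in the diagonal are compact and finite in number. On each of them the projection of $a$ to $U$ is constant, by the maximum principle. This projection has finite fibers, so each such component is a point. The claim follows.

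Let $E\subset D\cup G$ be any finite set that contains the points of these pairs, the tangencies, cusps and positive nodes of $D$, the points of $D\cap G$, and the points of $G$ that are not folds of $g$, and whose remaining points lie on $G$. Put $P=R\cap f^{-1}(E)$. Then $f$ and $h$ are holomorphic near $P$. Moreover, if $p\neq p'$ are points of $R$ with $h(p)=h(p')$, then one of the following holds:
\begin{enumerate}
\item[(A)] $p$ and $p'$ both lie in $P$;
\item[(B)] $f(p)=f(p')$ lies in $G-E$;
\item[(C)] $f(p)=f(p')$ lies on a double disk and not in $E$, and $p,p'$ belong to the two branches \eqref{branches}.
\end{enumerate}

We check that $h$ is plumbed at $P$. The set $R-P$ is the disjoint union of $f^{-1}(G-E)$ and $R_f-P$. The first of these is an unbranched cover of the noncompact surface $G-E$, and $f$ is a local diffeomorphism along it. There we pull back the model for $g$ given by Example \ref{holex}.

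Every component of $R_f$ meets $f^{-1}(G)$, since each strand of $D$ meets $G$ in each $B_q$. So $R_f-P$ has no compact component. The charts $(z,\sqrt{w-\gamma(z)})$ identify a neighborhood of it with a neighborhood of the zero section in a line bundle $\nu$, whose square is the pullback of $\OO(1)$. Choose a frame $\mathbf e$ of $\nu$. We can take $\mathbf e$ holomorphic on the punctured disks about $P$, since every homotopy class of frames on a punctured disk contains a holomorphic one. Then $\Theta(v,y)=g(f(v)+y\,\mathbf e(v)^2)$ gives the required model, the sum being taken in a fiber of $\OO(1)$.

\smallskip
{\em Step 4: the velocity.} We now choose $E$ as above, and a smooth section $\xi$ of $h^*T\cp$, so that:
\begin{enumerate}
\item[(a)] $\xi$ is holomorphic near $P$;
\item[(b)] in case (B), the vectors $\xi(p)$ and $\xi(p')$ have different classes in $\Lambda$;
\item[(c)] over each double disk, $\xi$ is zero on the first branch and is a positive constant multiple of $\partial_y$ on the second.
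\end{enumerate}

Put $e=d+2$. On each $F_q$ there is a meromorphic function $s_q$, regular away from the poles of $w$, such that
\[
s_q=j\,w^e+O(|w|^{e-1})\quad\mbox{at the $j$th pole},\qquad j=1,\ldots,n,
\]
and such that $s_q(c_1)=0$ and $s_q(c_2)=1$ if $q$ was a negative node. To see this, consider a component of $F_q$ containing $n'\geq1$ poles and $d'\leq d$ critical points. Its canonical degree is $d'-2n'$, which is less than $(e-1)n'-2$. So by Riemann--Roch the leading coefficients and the two values can be prescribed freely. Since $s_q$ separates the points of a fiber of $w$ near infinity, it does so in all but finitely many fibers.

The curve $G$ is connected, and $\deg\Lambda\geq e(3m-3)$ by \eqref{degree}. Hence $\Lambda$ has a smooth section $\tau$ that equals $w^e\partial_y$ on the disk $\{|w|\leq3r'\}$ about each $q\in L\cap G$, and has no other zeros except possibly at one point $q_0$, near which it is holomorphic. Neither $s_q$ nor $\tau$ depends on $\lambda$.

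The part of $G$ outside the $B_q$ misses a fixed disk bundle about $L$, which contains $D$ when $\lambda$ is small. The complement of this disk bundle is a ball about the pole. Over it $f$ is a trivial covering, with sheets numbered $1,\ldots,n$. Define
\[
\xi=\lambda^e s_q(c)\,\partial_y\qquad\mbox{near } f^{-1}(B_q),
\]
so that (c) holds. Along $f^{-1}(G)$ we prescribe the class of $\xi$ in $\Lambda$ as follows. Over the disks $\{|w|\leq2r'\}$ we use the same formula. Outside the disks $\{|w|\leq3r'\}$ we use $j\tau$ on the $j$th sheet. Over an annulus $\{2r'\leq|w|\leq3r'\}$, the fiber coordinate of $f(\zeta,c)$ is $\lambda w(c)$, so the first formula equals $(j+O(\lambda))\tau$ on the $j$th sheet. For small $\lambda$ we can therefore interpolate linearly across the annulus, keeping the $n$ values distinct.

By a partition of unity there is a section $\xi$ with these values, which we take to be holomorphic near $f^{-1}(q_0)$. It is also holomorphic near the part of $f^{-1}(G)$ lying over the $B_q$. Its classes in $\Lambda$ fail to separate a fiber of $f$ only over $q_0$ and over finitely many points of $G$ in the $B_q$. We include these points in $E$, and (b) holds.

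Finally, suppose $\xi$ is not yet holomorphic near some $p\in P$. Then $f(p)$ is not on a double disk, since the points of $E$ on such a disk lie over its interior. If $f(p)\in G$, the classes of $\xi$ separate the fiber over $f(p)$. So we can make $\xi$ constant near $p$, in a holomorphic trivialization, by a $C^0$--small change supported close to $p$, without affecting (b) or (c). This gives (a).

\smallskip
{\em Step 5: the perturbation.} Choose an affine chart $\cee^2\subset\cp$ containing $h(P)$. Let $W$ be a union of small disjoint coordinate balls about the points of $P$, on whose closures $h$ and $\xi$ are holomorphic. On $W$ set
\[
h_{\epsilon,b}=h+\epsilon\xi+b,
\]
where $\epsilon$ is real and $b$ consists of a polynomial map $\cee^2\to\cee^2$ of degree at most $11$ for each ball. Extend this to a smooth family of maps on $X$ with $h_{0,0}=h$ and with $\epsilon$--derivative $\xi$ at the origin. For instance, cut off $b$ outside $W$ and use the exponential map of a metric that is Euclidean near the closure of $h(W)$. Let $h'_{\epsilon,b}$ be the family given by Theorem \ref{foldthm}.

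Polynomials of degree at most $11$ realize arbitrary $3$--jets at any three distinct points. We can therefore apply parametric multijet transversality, together with Whitney's classification of stable maps of the plane in its holomorphic form (see \cite{MN}). For each $\epsilon$ and almost every $b$, the map $h_{\epsilon,b}|_W$ has only folds and cusps, and is injective on its critical set except for transverse double points between folds. For each small $\epsilon>0$ choose such a $b$ with $|b|\leq\epsilon^2$, and write $f_\epsilon=h'_{\epsilon,b}$.

We claim that as $\epsilon\to0$, all pairs of distinct critical points of $f_\epsilon$ with the same image approach $P\times P$. If not, a sequence of such pairs converges to a pair $(p,p')\in R\times R$ outside $P\times P$, with $h(p)=h(p')$. We cannot have $p=p'$, because near a point of $R-P$ the maps $f_\epsilon$, restricted to their critical surfaces, converge in $C^1$ to an embedding. So we are in case (B) or (C).

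In case (B), take coordinates $(x,y)$ at $h(p)$ in which $g(G)$ is $\{y=0\}$. The branches of $f_\epsilon$ coming from neighborhoods of $p$ and $p'$ are graphs
\[
y=\epsilon V(x)+O(\epsilon^2),\qquad y=\epsilon V'(x)+O(\epsilon^2),
\]
where $V$ and $V'$ are the normal velocities. By (b) and the observation following Theorem \ref{foldthm}, $V\neq V'$ at $h(p)$. So the graphs are disjoint in a fixed neighborhood of $h(p)$ for small $\epsilon$, a contradiction.

In case (C), use the coordinates $(x,y)$ of Step 1. The two branches are graphs
\[
y=\epsilon V(x)+O(\epsilon^2),\qquad y=Y(x)+\epsilon V'(x)+O(\epsilon^2),
\]
and $\re Y\geq0$ by \eqref{oneside}. By (c), at $h(p)$ we have $V=0$, while $V'$ is real and positive. In a fixed neighborhood of $h(p)$ the second graph thus has strictly larger real part than the first for small $\epsilon>0$, again a contradiction.

Now take $f'=f_\epsilon$ for small $\epsilon$. Every critical point that is not a fold, and every pair of critical points with a common image, lies in $W'$. There $f'=h_{\epsilon,b}$ is holomorphic and generic. By Theorem \ref{foldthm} the form $\omega_{f'}$ is isotopic to $\omega_h$, and the proof is complete.
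\end{proof}

It remains to find the almost complex structures. An almost complex structure for which the branch curve is holomorphic need not lift smoothly across the folds, so we choose it with some care.

\begin{lemma}\label{Jlemma}
For the covering $f'$ constructed above there are almost complex structures $J$ on $X$ and $J_0$ on $\cp$, tamed by $\omega_{f'}$ and $\Omega$, with $df'\circ J=J_0\circ df'$.
\end{lemma}

\begin{proof}
Let $D_2$ be the part of the branch curve parametrized by the surface $R_2$ in the proof of Theorem \ref{foldthm}, and let $D_1$ be the closure of the rest. The map $f'$ is holomorphic near the preimage of $D_1$. By Step 5, for small $\epsilon$ the surface $D_2$ is embedded and contains no singular point. Near $D_2$ the branch curve is cut out by the function \eqref{defining}, which is holomorphic near $\partial D_2$. Near $D_1$ it is cut out by reduced holomorphic equations. Together these equations define a section $\mathbf y$ of a complex line bundle over a neighborhood of the branch curve, with bundle and section holomorphic near $D_1$.

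Choose a connection $\nabla$ compatible with the holomorphic structure near $D_1$. There $\nabla\mathbf y$ is complex linear for the standard structure on $\cp$. Near $D_2$ it is surjective with symplectic kernel $H$. The complex structure $j'$ that it induces on the symplectic complement of $H$ is positively oriented, since this is so near $\partial D_2$ and each component of $D_2$ has boundary. In this splitting, the tame structures making $\nabla\mathbf y$ complex linear have the form
\[
\begin{pmatrix} j&B\\0&j'\end{pmatrix},
\]
where $j$ is any positive complex structure on $H$ and, given $j$, the map $B$ ranges over a convex set containing $0$. They form a contractible space. So there is a tame $J_0$ on $\cp$ that is standard near $D_1$ and makes $\nabla\mathbf y$ complex linear near $D_2$.

Let $J$ be the pullback of $J_0$ to the regular points of $f'$. It extends smoothly over the preimage of $D_1$. Near a point of $D_2$, the $(1,0)$--forms of $J_0$ are spanned by $dy+yA$ and a second form $\theta$, where $y$ is the function \eqref{defining}, $A$ is the connection form, and $\theta$ is nonzero on $TD_2$. At the fold above this point $y\circ f'=u^2$, so for $u\neq0$ the $(1,0)$--forms of $J$ are spanned by
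\[
2\,du+u\,f'^*A\qquad\mbox{and}\qquad f'^*\theta .
\]
These are smooth, and along $u=0$ they still define a real isomorphism $TX\to\cee^2$. Thus $J$ extends smoothly to $X$, and $df'$ is complex linear everywhere by continuity.

Finally, $f'^*\Omega(v,Jv)\geq0$, with equality only for $v\in\ker df'$. An adapted form $\eta$ satisfies $\eta(v,Jv)>0$ for all nonzero $v\in\ker df'$. By compactness of the unit tangent bundle, $f'^*\Omega+\kappa\eta$ tames $J$ for small $\kappa>0$.
\end{proof}

\end{document}
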